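# Diophantine stability with density one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be any abelian variety over a number field $K$, let $\ell$ be any odd prime, and let $\Gamma$ be a finite abelian $\ell$-group. We prove unconditionally that $A(L)=A(K)$ for 100% of the $\Gamma$-extensions $L/K$, ordered by conductor. This answers a question of Mazur and Rubin. The same holds for every curve of positive genus. Both results follow from a generic vanishing theorem for Selmer groups of twists of an arbitrary irreducible $\ell$-adic representation.

## 1. Introduction

Throughout, $K$ is a number field, $\ell$ is an odd prime, and $\Gamma\ne1$ is a finite abelian $\ell$-group. We order $\Gamma$-extensions of $K$, and homomorphisms $G_K\to\Gamma$, by the norm of the conductor. *Almost all* means density one in this ordering. For $\Gamma=\mathbb Z/\ell$ this is the ordering by discriminant.

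A variety $A/K$ is *diophantine-stable* for $L/K$ if $A(L)=A(K)$. Let $A$ be a simple abelian variety with all its endomorphisms defined over $K$. Mazur and Rubin [MR1], using an appendix by Larsen, proved that for a positive density set of primes $\ell$ and all $n$, $A$ is diophantine-stable for infinitely many cyclic extensions of degree $\ell^n$. They asked whether the hypotheses on $A$ can be removed. Later, motivated by conjectures of David, Fearnley and Kisilevsky [DFK], they asked for much more [MR2, Question A]:

> For every abelian variety, every odd prime $\ell$ and every $n$, do the diophantine-stable cyclic extensions of degree $\ell^n$ have density one?

The best previous results that I know are these.

* The lower bound in [MR1] falls short of a positive proportion by a power of the logarithm. So do the bounds for modular abelian varieties over $\mathbb Q$ obtained from $L$-values in [FKK], [KN], [FN].
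* For elliptic curves with large mod $\ell$ image, Klagsbrun, Mazur and Rubin [KMR] found the distribution of the first Selmer group in a nonstandard ordering. Under the extended Riemann hypothesis, Keliher and Park [KP] deduced that the rank is unchanged in a positive proportion of cyclic extensions of degree $\ell$, ordered by the product of the ramified primes.
* Smith [S2, Theorem 1.1] proved that the rank of any abelian variety has bounded moments over cyclic extensions of degree $\ell$. His theory of higher Selmer groups [S1], [S2] treats quadratic twists of abelian varieties, but not their twists of odd order; see [El, §6.4].

We answer the question in full.

**Theorem 1.1.** *Let $A/K$ be an abelian variety. For almost all $\Gamma$-extensions $L/K$,*
$$A(L)=A(K)\qquad\text{and}\qquad \operatorname{corank}\mathrm{Sel}_{\ell^\infty}(A/L)=\operatorname{corank}\mathrm{Sel}_{\ell^\infty}(A/K).$$

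**Corollary 1.2.** *Let $C/K$ be a geometrically irreducible curve of geometric genus at least one. Then $C(L)=C(K)$ for almost all $\Gamma$-extensions $L/K$.*

A positive proportion of $\Gamma$-extensions split completely at any given finite set of places [Wo]. So every such $A$ and $C$ is $\ell$-diophantine-stable, in the sense of [MR1], for every odd $\ell$. For $\Gamma=\mathbb Z/2$, Theorem 1.1 is false for parity reasons.

**Corollary 1.3.** *Let $E/\mathbb Q$ be an elliptic curve, and let $\ell\ge5$ be a good ordinary prime with $E[\ell]$ irreducible. Suppose that the cyclotomic main conjecture holds for $(E,\ell)$ with $\mu=0$. Then, for each $n\ge1$, we have $L(E,\chi,1)\ne0$ for almost all Dirichlet characters $\chi$ of order $\ell^n$.*

*If $L(E,1)\neq0$, the hypotheses hold for all large $\ell$ with $a_\ell(E)\ne0,1$.*

These results come from a general theorem. Let $\eta:\Gamma\to\overline{\mathbb Q}_\ell^\times$ be a nontrivial character and put $\Phi=\mathbb Q_\ell(\eta)$. Let $V$ be an irreducible continuous representation of $G_K$ over $\Phi$, of finite dimension $r$. Assume it is unramified outside a finite set $\Sigma\supset\{v\mid\ell\infty\}$. Put $V^*=\mathrm{Hom}(V,\Phi(1))$. For $\varphi:G_K\to\Gamma$ write
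$$\chi=\eta\circ\varphi,\qquad V_\chi=V\otimes\chi,\qquad V^*_\chi=V^*\otimes\chi^{-1}.$$

For each $v\in\Sigma$, fix an arbitrary subspace of $H^1(K_v,V_\chi)$ depending only on the restriction of $\chi$ to the decomposition group $G_v$. For $v\notin\Sigma$ take the unramified subspace. These local conditions define $\mathrm{Sel}(V_\chi)\subset H^1(K,V_\chi)$, and their annihilators define $\mathrm{Sel}(V_\chi^*)$.

**Theorem 1.4.** *For almost all $\varphi:G_K\to\Gamma$, at least one of $\mathrm{Sel}(V_\chi)$ and $\mathrm{Sel}(V^*_\chi)$ is zero.*

**Method.** We use Smith's idea of comparing the twists at the vertices of a cube. Lemma 4.1 and Proposition 4.2 are modelled on his closure lemma and his formula for differences of Cassels–Tate pairings [S1]. We do not compute a distribution. We show only that, with probability bounded below, the $k$-th descent removes something. Three points let us drop all hypotheses on the residual representation.

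1. The lattice in $V$ is chosen after the Selmer classes (§7).
2. The $k$-th descent is governed by an expression $\langle n',m\rangle+(-1)^k\langle n,m'\rangle$. Since $\ell$ is odd, it cannot vanish for both parities of $k$ unless both terms vanish.
3. The averaged Chebotarev theorem of Lemke Oliver and Smith [LS] gives errors small enough to condition on Selmer groups of unbounded size.

## 2. Approximate Selmer classes

Choose $g_0\in\Gamma$ such that $\zeta=\eta(g_0)$ generates $\eta(\Gamma)$, and let $q$ be the order of $g_0$. Put $\mathcal O=\mathbb Z_\ell[\zeta]$ and $\lambda=\zeta-1$. Then $\mathcal O/\lambda=\mathbb F_\ell$ and $\chi\equiv1\pmod\lambda$.

A *lattice* is a $G_K$-stable $\mathcal O$-lattice. For a lattice $T\subset V$ put $T^*=\mathrm{Hom}(T,\mathcal O(1))$ and $\bar T=T/\lambda T$. By irreducibility and compactness, there is a $c$ such that every element of $T\setminus\lambda T$ generates a Galois submodule containing $\lambda^cT$. Hence there are finitely many lattices up to scaling. Let $\mathcal T$ be a set of representatives.

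Enlarge $\Sigma$ so that it generates the class group, using unramified conditions at the new places. Let $F$ be generated over $K$ by $\mu_q$, the $q$-th roots of the $\Sigma$-units, and the splitting fields of all the $\bar T$. It is finite and Galois over $K$, and unramified outside $\Sigma$.

For finite $S\supset\Sigma$, let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Cochains are continuous and inhomogeneous. For $v\nmid\ell\infty$ we often use the following fact.

**(U)** A local 2-cocycle inflated from the unramified quotient $\hat{\mathbb Z}$ of $G_v$ has invariant zero. In particular, so does the cup product of two 1-cocycles that vanish on inertia.

Fix a lattice $T$. Call a cocycle $G_v\to T_\chi$ *admissible* if its class in $H^1(K_v,V_\chi)$ satisfies the local condition, and similarly for $T_\chi^*$. Admissible cocycles form a saturated submodule of the 1-cochains, containing the coboundaries. The cup product of admissible cocycles in $T^*_\chi$ and $T_\chi$ has invariant zero.

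Let $Z_N(\chi)$ be the module of cocycles $G_K\to T_\chi/\lambda^N$ whose restriction to every $G_v$ lifts to an admissible cocycle. Define $Z_N^*(\chi)$ in the same way from $T^*_\chi$. If $v\notin\Sigma$ and $\chi$ is unramified at $v$, the condition says that the cocycle vanishes on inertia. For $N\ge2$ put
$$Q_N(\chi)=\operatorname{im}\big(Z_N^*(\chi)\to Z_2^*(\chi)\big).$$
This is a decreasing sequence of finite modules.

**Lemma 2.1.** *We have $|Z_1(\chi)|\asymp|Z_1^*(\chi)|$, uniformly in $\chi$.*

*Proof.* The local conditions on $\bar T$ and $\bar T^*$ are exact annihilators [Ru, Proposition 1.4.3]. At $v\notin\Sigma$ the condition on $\bar T$ has order $|H^0(K_v,\bar T)|$. This is clear if $\chi$ is unramified at $v$. Otherwise $H^0(K_v,T_\chi)=0$ and $H^1(K_v,T_\chi)$ is finite, so
$$|H^1(K_v,T_\chi)/\lambda|=|H^1(K_v,T_\chi)[\lambda]|=|H^0(K_v,\bar T)|.$$
Now apply the Greenberg–Wiles formula [NSW, 8.7.9]. ∎

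We need a form of the Cassels–Tate pairing (compare [Fl]) with general coefficients. Let $\Lambda$ be a finite commutative $\mathcal O$-algebra, $\mathfrak j$ an ideal with $\mathfrak j^2=0$, and $\chi:G_S\to\Lambda^\times$ a character. Let $a,b$ be 1-cochains of $G_S$ in $T\otimes\Lambda(\chi)$ and $T^*\otimes\Lambda(\chi^{-1})$ that are cocycles modulo $\mathfrak j$. For $v\in S$, let $a_v$ be a cocycle of $G_v$ congruent to $a$ modulo $\mathfrak j$.

Then $b\cup da$ is a 3-cocycle in $\Lambda(1)$. Since $\mathrm{cd}_\ell\,G_S\le2$, we can write $b\cup da=d\epsilon$. Each $\epsilon+b\cup(a-a_v)$ is a 2-cocycle of $G_v$. Put
$$\Theta=\sum_{v\in S}\operatorname{inv}_v\big(\epsilon+b\cup(a-a_v)\big)\in\Lambda.\tag{2.1}$$
By reciprocity this is independent of $\epsilon$. The construction commutes with homomorphisms of coefficient rings.

For $a\in Z_N(\chi)$ and $b\in Z_N^*(\chi)$, take $\Lambda=\mathcal O/\lambda^{2N}$ and $\mathfrak j=(\lambda^N)$. Use arbitrary cochain lifts of $a,b$ and admissible lifts $a_v$. Call the result $\Theta_N(a,b)$.

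**Lemma 2.2.** *The element $\Theta_N(a,b)$ is independent of the lifts and of $S$, and it is additive in $a$. If $1\le j\le N$ and $b\bmod\lambda^j$ lifts to $Z^*_{N+j}(\chi)$, then $\Theta_N(a,b)\equiv0\pmod{\lambda^{N+j}}$.*

*Proof.* Formula (2.1) involves $b$ only modulo $\mathfrak j$. Changing $a$ by $\delta\equiv0\bmod\mathfrak j$ changes $\epsilon$ by $-b\cup\delta$, so the local terms are unchanged. By saturation, two choices of $a_v$ differ by $\lambda^N$ times an admissible cocycle, which pairs to zero with $b$. New places of $S$ contribute zero by (U). Additivity is clear.

For the last claim, work modulo $\lambda^{N+j}$. There (2.1) involves only $b\bmod\lambda^j$, so we may assume $b\in Z^*_{N+j}(\chi)$. Take $\epsilon=-b\cup a$. The local terms become $-b\cup a_v$, which have invariant zero. ∎

## 3. Grids of twists

### 3.1. Counting

Let $\mathcal F(X)$ be the set of $\varphi:G_K\to\Gamma$ whose conductor has norm at most $X$. Let $S(\varphi)$ be the union of $\Sigma$ and the primes ramified in $\varphi$. Put
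$$w=\sum_{1\ne g\in\Gamma}[K(\mu_{\operatorname{ord}g}):K]^{-1}\ge1.$$
By Wood [Wo, Theorem 3.1], the number of surjective $\varphi\in\mathcal F(X)$ is asymptotic to a positive multiple of $X(\log X)^{w-1}$.

By class field theory, $\varphi$ is determined up to boundedly many choices by its restrictions to the local unit groups $O_v^\times$. For nonnegative multiplicative $f$ that is bounded on prime powers, we have [Te, Theorem III.3.5]
$$\sum_{n\le X}f(n)\ll\frac X{\log X}\sum_{n\le X}\frac{f(n)}n .$$
Also, by Chebotarev,
$$\sum_{\mathrm Nv\le X}\frac{|\mathrm{Hom}(O_v^\times,\Gamma)|-1}{\mathrm Nv}=w\log\log X+O(1).$$
Counting tuples of local restrictions gives $|\mathcal F(X)|\asymp X(\log X)^{w-1}$. In particular, a positive proportion of the $\varphi$ are surjective.

The same count gives two bounds for a random $\varphi\in\mathcal F(X)$. If $\mathfrak d$ is squarefree and prime to $\Sigma$, then
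$$\mathbb P(\text{every prime of }\mathfrak d\text{ ramifies})\ll|\Gamma|^{\omega(\mathfrak d)}/\mathrm N\mathfrak d .\tag{3.1}$$
If $\mathcal M$ is a set of nontrivial homomorphisms $O_v^\times\to\Gamma$, with varying $v\notin\Sigma$ of norm at most $X$, then
$$\mathbb E\,2^{-\#\{v\,:\ \varphi|_{O_v^\times}\in\mathcal M\}}\ll\exp\Big(-\tfrac12\sum_{\mathcal M}1/\mathrm Nv\Big).\tag{3.2}$$

### 3.2. Grids

Let $\mathcal P$ be the set of primes outside $\Sigma$ that split completely in $F$. Fix a generator $\xi$ of $\mu_q$, and use $\xi^{q/\ell}$ to identify $\mu_\ell$ with $\mathbb F_\ell$.

Let $\mathfrak P$ be a prime of $\bar K$ above $\mathfrak p\in\mathcal P$. Choose a Frobenius element $y_{\mathfrak P}\in G_F$. Choose an inertia element $\tau_{\mathfrak P}$ that multiplies the $q$-th roots of a uniformizer by $\xi$. It generates the pro-$\ell$ quotient of inertia. So any of our cocycles that vanishes at $\tau_{\mathfrak P}$ vanishes on that inertia group.

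By class field theory, as in [MR1, §9], there is a unique $\varphi_{\mathfrak P}:G_K\to\langle g_0\rangle$ that is unramified outside $\mathfrak p$, is trivial at the places of $\Sigma$, and sends $\tau_{\mathfrak P}$ to $g_0$. As $\mathfrak P$ varies over $\mathfrak p$, we obtain $[K(\mu_q):K]$ homomorphisms, equally often.

Let $v\notin\Sigma\cup\{\mathfrak p\}$, and let $\pi_v$ generate $v$ in the ring of $\Sigma$-integers. Artin reciprocity and the formula for the tame symbol show that
$$\varphi_{\mathfrak P}|_{G_v}\ \text{ depends only on the action of }y_{\mathfrak P}\text{ on }\pi_v^{1/q}.\tag{3.3}$$

Fix an integer $R\ge1$, then an integer $D$ that is large in terms of $R$, and let $X\to\infty$. A quantity is *negligible* if it is $O(\exp(-(\log X)^\delta))$ for some fixed $\delta>0$. Negligible terms and $o(1)$ terms may depend on $R$, $D$ and the fixed data, and are otherwise uniform.

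Put $Y=\exp\sqrt{\log X}$. An *interval* is a set $(Y(1+1/R)^j,\,Y(1+1/R)^{j+1}]$, with $j\ge0$, contained in $(Y,3X]$.

Let $\tilde K$ be the compositum of the finitely many Galois extensions of $K$ of degree at most $D$ that are unramified outside $\Sigma$ and the primes of norm at most $3X$. Choose one prime of $\bar K$ above each prime of $\tilde K$. Each interval then gives a finite probability space $P$ of primes $\mathfrak P$: pick $\mathfrak p\in\mathcal P$ uniformly with norm in the interval, and then pick a prime of $\tilde K$ above it uniformly.

A *grid of dimension $k\le R$* consists of a homomorphism $\varphi_0$ and the spaces $P_1,\dots,P_k$ of $k$ distinct intervals. Its points are $x=(\mathfrak P_1,\dots,\mathfrak P_k)\in\prod P_i$. We write
$$\varphi_x=\varphi_0\prod_i\varphi_{\mathfrak P_i},\qquad\chi_x=\eta\circ\varphi_x,\qquad S_0=S(\varphi_0),\qquad S_x=S(\varphi_x).$$
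We require that no prime of $S_0$ has norm in one of the $k$ intervals, and that every $\varphi_x$ lies in $\mathcal F(3X)$. At the prime below $\mathfrak P_i$ we always use the decomposition group of $\mathfrak P_i$. Freezing some coordinates of a grid gives a grid of smaller dimension.

**Lemma 3.1.** *There is a set $\mathcal G\subset\mathcal F(3X)$ that contains all but $o(|\mathcal F(X)|)$ elements of $\mathcal F(X)$ and is a disjoint union of images of $R$-dimensional grids. The map $x\mapsto\varphi_x$ carries the measure on each grid to the uniform measure on its image.*

*Proof.* Call an interval *usable* for $\varphi$ if it contains the norm of exactly one ramified prime $\mathfrak p$, this prime lies in $\mathcal P$, and $\varphi$ agrees with some $\varphi_{\mathfrak P}$ on inertia at $\mathfrak p$.

By (3.1), the probability that two ramified primes lie in one interval is $O(R/\log Y)$. Since $\sum1/\mathrm N\mathfrak p\to\infty$ over $\mathfrak p\in\mathcal P$ with $Y<\mathrm N\mathfrak p\le X$, (3.2) shows that almost every $\varphi$ has at least $R$ usable intervals.

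Vary the primes in the $R$ smallest usable intervals. This multiplies the norm of the conductor by at most $(1+1/R)^R<3$. It does not change which intervals are usable, so the resulting grids are equal or have disjoint images. The claim about measures follows from the count of the $\varphi_{\mathfrak P}$ above. ∎

### 3.3. Chebotarev on most grids

Call a finite set $S\supset\Sigma$ *regular* if
$$\big|\mathbb E_{\mathfrak P\in P}\,f(y_{\mathfrak P})\big|\le\exp(-(\log X)^{1/7})$$
for every interval, every Galois extension $K'/K$ of degree at most $D$ that contains $F$ and is unramified outside $S$, and every $f:\mathrm{Gal}(K'/F)\to\mathbb C$ of mean zero with $|f|\le1$.

**Lemma 3.2.** *There is a set of "typical" elements, forming a proportion $1-o(1)$ of $\mathcal F(3X)$, such that every grid with a typical $\varphi_x$ has the following properties.*

1. *$|S_0|\le(\log\log X)^2$, and $S_0$ is regular.*
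2. *For independent random points $x,x',x''$, the set $S_x\cup S_{x'}\cup S_{x''}$ is regular outside an event of negligible probability.*

We call such a grid *good*.

*Proof.* We use the following theorem of Lemke Oliver and Smith [LS, §1.2]. Fix $0<\varepsilon<1$. Call a nontrivial Galois extension $K'/K$, of absolute discriminant $\Delta$, *bad* if some faithful irreducible character $\theta$ of its group satisfies
$$\Big|\sum_{\mathrm N\mathfrak p\le H}\theta(\mathrm{Frob}_{\mathfrak p})\Big|\ge\frac H{\log H}\,e^{-c'\sqrt{\log H}}\quad\text{for some }H\ge(\log\Delta)^{2+[K':K]/(2\varepsilon)}.$$
Here $c'=\min\big(\sqrt\varepsilon/18,\ 1/(29[K':\mathbb Q]^{1/2})\big)$. The theorem states that there are at most $t^{\varepsilon+o(1)}$ bad extensions of degree at most $D$ with $\Delta\le t$.

Take $\varepsilon=1/(10D)$ and consider only extensions of degree at most $D$. Let $\mathfrak r(K')$ be the product of the ramified primes outside $\Sigma$. Since $\Delta\ll\mathrm N\mathfrak r^D$, the sum of $\mathrm N\mathfrak r^{-1/4}$ over bad fields converges.

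Let $\mathcal B_X$ be the set of bad fields for which the bound
$$\Big|\sum_{\mathrm N\mathfrak p\le H}\theta(\mathrm{Frob}_{\mathfrak p})\Big|\le\frac H{\log H}\,e^{-(\log H)^{1/3}}\qquad(H\ge Y)\tag{3.4}$$
fails for some faithful irreducible $\theta$. By the classical Chebotarev theorem with error term, each fixed field lies outside $\mathcal B_X$ for large $X$. Hence $\sum_{\mathcal B_X}\mathrm N\mathfrak r^{-1/4}=o(1)$.

Let $S$ be one of the sets in the lemma, and suppose that no field in $\mathcal B_X$ is unramified outside $S$. We claim that $S$ is regular. Fields unramified outside $S$ have $\log\Delta\ll\log X$, so for large $X$ they all satisfy (3.4), whether bad or not. Given $f$, extend it by zero to $\mathrm{Gal}(K'/K)$ and average it over conjugation. The result is a bounded combination of nontrivial irreducible characters, each of which is faithful on some quotient. An interval starting at $H$ contains $\gg_RH/\log H$ primes of $\mathcal P$. The claim now follows from (3.4).

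Define a weight, increasing in $S$, by
$$\mathrm{wt}(S)=\sum_{K'\in\mathcal B_X,\ \mathrm N\mathfrak r>Y}\ \ \prod_{\mathfrak p\mid\mathfrak r,\ \mathfrak p\notin S}\mathrm N\mathfrak p^{-1/2}.$$
By (3.1), the mean of $\mathrm{wt}(S(\varphi))$ is $\ll\sum_{\mathrm N\mathfrak r>Y}\mathrm N\mathfrak r^{-1/3}\ll Y^{-1/12}$, and the mean of $|S(\varphi)|$ is $\ll\log\log X$. Call $\varphi$ *typical* if

* $|S(\varphi)|\le(\log\log X)^2$,
* $\mathrm{wt}(S(\varphi))\le Y^{-1/20}$, and
* no field in $\mathcal B_X$ is unramified outside $S(\varphi)$.

Markov's inequality and (3.1) show that almost all $\varphi$ are typical. Property 1 follows because $S_0\subset S(\varphi_x)$.

For property 2, suppose that $K'\in\mathcal B_X$ is unramified outside $S_x\cup S_{x'}\cup S_{x''}$. Then $\mathfrak r$ has prime factors outside $S_0$, and all of them lie below coordinates of the three points. In particular $\mathrm N\mathfrak r>Y$. For a given $K'$ this has probability at most $\prod_{\mathfrak p\mid\mathfrak r,\,\mathfrak p\notin S_0}\mathrm N\mathfrak p^{-1/2}$. The total probability is at most $\mathrm{wt}(S_0)\le Y^{-1/20}$. ∎

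## 4. Cubes

Fix a lattice $T$ and a grid of dimension $k\ge4$.

### 4.1. Types, labels and colours

The *type* of a point $x$ consists of the restrictions $\chi_x|_{G_v}$ for $v\in S_0$ and the values $\chi_x(y_{\mathfrak P_i})$ for $1\le i\le k$.

The cocycles of $G_{S_0}$ in $\bar T$ and in $\bar T^*$ form spaces of dimension $O(|S_0|)$. So we can choose $\Omega\subset G_K$, of size $O(|S_0|)$, such that no nonzero cocycle in these spaces vanishes on $\Omega$.

The *label* of a cocycle $a:G_{S_x}\to T_{\chi_x}/\lambda^j$ is the list of its values on $\Omega$ and at $\tau_{\mathfrak P_1},\dots,\tau_{\mathfrak P_k}$. The label determines $a$. Indeed, if the label is zero, the leading $\lambda$-adic coefficient of $a$ is a cocycle of $G_{S_0}$ in $\bar T$ that vanishes on $\Omega$.

Let $W(x)$ be the module of cocycles $a:G_{S_x}\to T_{\chi_x}/\lambda^k$ such that

* $a|_{G_v}$ lifts to an admissible cocycle for each $v\in S_0$, and
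* $a(\tau_{\mathfrak P_i})=\lambda m_i$ for some $m_i\in T$, for each $i$.

Define $W^*(x)$ in the same way, writing $b(\tau_{\mathfrak P_i})=\lambda n_i$.

On $G_{\mathfrak P_i}$, the cocycle $a-dm_i$ vanishes on inertia. Its values are therefore fixed by $\tau_{\mathfrak P_i}$, which acts as $\zeta$. Thus
$$a\equiv dm_i\pmod{\lambda^{k-1}}\quad\text{on }G_{\mathfrak P_i}.\tag{4.1}$$
The same argument applies to $b$. So $a$ and $b$ reduce to elements of $Z_{k-1}(\chi_x)$ and $Z^*_{k-1}(\chi_x)$, and we may define
$$\Theta(x;a,b)=\Theta_{k-1}(a,b)\bmod\lambda^{k+1}.$$
Lemma 2.2 gives
$$Q_{k-1}(\chi_x)=Q_{k+1}(\chi_x)\quad\Longrightarrow\quad\Theta(x;a,b)=0.\tag{4.2}$$

The *colours* of a conjugate $\tau=\sigma\tau_{\mathfrak P_i}\sigma^{-1}$ are $m(\tau)=a(\tau)/\lambda\in\bar T$ and $n(\tau)=b(\tau)/\lambda\in\bar T^*$. The name comes from Fox colourings of links. The cocycle rule gives
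$$m(\tau)=\sigma m_i-\bar a(\sigma),\qquad n(\tau)=\sigma n_i+\bar b(\sigma),\tag{4.3}$$
where bars denote reduction modulo $\lambda$.

Call $(a,b)$ *nondegenerate* if, after renumbering the coordinates, $a(\tau_{\mathfrak P_k})=b(\tau_{\mathfrak P_k})=0$ and there are conjugates $\tau_i$ of $\tau_{\mathfrak P_i}$, for $i=1,2,k-1$, with
$$\big\langle n(\tau_{k-1}),\,m(\tau_1)-m(\tau_2)\big\rangle+(-1)^k\big\langle n(\tau_1)-n(\tau_2),\,m(\tau_{k-1})\big\rangle\ne0.\tag{4.4}$$
The cocycles $\bar a,\bar b$ factor through $G_{S_0}$, so they are determined by their values on $\Omega$. By (4.3), nondegeneracy depends only on the labels, and not on $x$.

### 4.2. Closure

A *cube* is a pair of points $x^0=(\mathfrak P_i^0)$ and $x^1=(\mathfrak P_i^1)$ whose underlying primes satisfy $\mathfrak p_i^0\ne\mathfrak p_i^1$ for all $i$. For $I\subset[k]=\{1,\dots,k\}$, the vertex $x_I$ has coordinates $\mathfrak P_i^1$ for $i\in I$ and $\mathfrak P_i^0$ for $i\notin I$. Put $S=\bigcup_IS_{x_I}$.

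Consider $\mathcal O$-valued functions $f$ on the vertices. Put
$$t_i(I)=\lambda\cdot1_{i\in I},\qquad t_J=\prod_{i\in J}t_i,\qquad \partial_If=\sum_{J\subset I}(-1)^{|I\setminus J|}f(J).$$
Then $f=\sum_I\lambda^{-|I|}(\partial_If)\,t_I$. Let
$$\Lambda=\mathcal O[t_1,\dots,t_k]=\{f:\ \lambda^{|I|}\mid\partial_If\text{ for all }I\},\qquad\mathfrak m=(\lambda,t_1,\dots,t_k).$$
The ring $\Lambda$ is free over $\mathcal O$ on the $t_I$, and $t_i^2=\lambda t_i$. The ideal $\mathfrak m^j$ consists of the elements of $\Lambda$ that are divisible by $\lambda^j$ at every vertex.

The characters $\chi_{x_I}$ together form one character
$$\boldsymbol\chi=\chi_{x^0}\prod_i(1+t_i\psi_i):G_S\to\Lambda^\times,\qquad 1+\lambda\psi_i=\eta\circ\big(\varphi_{\mathfrak P^1_i}/\varphi_{\mathfrak P^0_i}\big).$$
For $\tau=\tau_{\mathfrak P_i^1}$ or $\tau_{\mathfrak P_i^0}$, write $s(\tau)=\boldsymbol\chi(\tau)-1$. This equals $t_i$ or $\lambda-t_i$, respectively.

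**Lemma 4.1.** *Suppose that the vertices $x_I$ with $I\ne[k]$ have the same type and carry cocycles $a_I\in W(x_I)$ with the same label. Then $x_{[k]}$ has that type and carries a cocycle $a_{[k]}\in W(x_{[k]})$ with that label. Moreover $\lambda^{|I|}\mid\partial_Ia$ for all $I$. The same holds for $W^*$.*

*Proof.* Comparing types at the vertices with $|I|\le2$ shows that
$$\psi_i=0\ \text{ on }G_v\ (v\in S_0)\ \text{ and on }G_{\mathfrak P_j^0},\,G_{\mathfrak P_j^1}\ (j\ne i).\tag{4.5}$$
Hence $x_{[k]}$ has the same type.

Choose $T$-valued lifts of the $a_J$ and argue by induction on $I\neq\emptyset$. By the inductive hypothesis,
$$\mathbf a'=\sum_{J\subsetneq I}\lambda^{-|J|}(\partial_Ja)\,t_J$$
is a cochain in $T\otimes\Lambda(\boldsymbol\chi)$. Its value at each $J\subsetneq I$ is $a_J$. Let $a'$ be its value at $I$. Since $\partial_I\mathbf a'=0$, the cochain $a'$ is a signed sum of the $a_J$.

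If an element of $T\otimes\Lambda$ vanishes modulo $\lambda^{|I|}$ at all $J\subsetneq I$, it does so at $I$ as well. Apply this to

* the values of $d\mathbf a'$,
* $\mathbf a'(\sigma)-a_\emptyset(\sigma)$ for $\sigma\in\Omega$, and
* $\mathbf a'(\tau)-s(\tau)m_i$ for $\tau=\tau_{\mathfrak P_i^0},\tau_{\mathfrak P_i^1}$.

We find that, modulo $\lambda^{|I|}$, the cochain $a'$ is a cocycle for $\chi_{x_I}$, factors through $G_{S_{x_I}}$, and has the given label.

If $I\ne[k]$, uniqueness gives $a'\equiv a_I$, that is, $\lambda^{|I|}\mid\partial_Ia$. If $I=[k]$, define $a_{[k]}=a'$. The conditions at $S_0$ hold because they are the same at all vertices and $a'$ is a signed sum of the $a_J$. ∎

### 4.3. Reciprocity

Suppose now that all vertices have the same type and carry pairs $(a_I,b_I)$ with the same labels, and that $m_k=n_k=0$. By Lemma 4.1, lifts of these form cochains $\mathbf a$ in $T\otimes\Lambda(\boldsymbol\chi)$ and $\mathbf b$ in $T^*\otimes\Lambda(\boldsymbol\chi^{-1})$. They are cocycles modulo $\mathfrak m^k$, and
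$$\mathbf a(\tau)\equiv s(\tau)m_i,\qquad\mathbf b(\tau)\equiv s(\tau)n_i\pmod{\mathfrak m^k}\qquad(\tau=\tau_{\mathfrak P_i^0},\tau_{\mathfrak P_i^1}).\tag{4.6}$$

Put $t=t_k$ and
$$\Lambda'=\Lambda/(\lambda,t)=\mathbb F_\ell[t_1,\dots,t_{k-1}]/(t_1^2,\dots,t_{k-1}^2),$$
with maximal ideal $\mathfrak m'$. Then $\Lambda/\lambda=\Lambda'[t]/(t^2)$. Modulo $\lambda$, write
$$\boldsymbol\chi=\chi'(1+t\psi),\qquad\mathbf a=\alpha+t\alpha',\qquad\mathbf b=\beta+t\beta'.$$
Here $\psi:G_S\to\mathbb F_\ell$ is a homomorphism with $\psi(\tau_{\mathfrak P_k^1})=1$ and $\psi(\tau_{\mathfrak P_k^0})=-1$.

Since $\mathfrak m^k\subset(\lambda,t)$, the cochains $\alpha$ and $\beta$ are cocycles over $\Lambda'$. By (4.6) they factor through $G_{S'}$, where $S'=S\setminus\{\mathfrak p_k^0,\mathfrak p_k^1\}$. They depend only on the *lower face* $\{x_I:k\notin I\}$.

**Proposition 4.2.** *There is a cochain $\gamma:G_{S'}\to\Lambda'(1)$ with $d\gamma=-\beta\cup\alpha$. For any such $\gamma$, let $\gamma^{\rm top}$ be its coefficient of $t_1\cdots t_{k-1}$. Then, with a universal sign,*
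$$\sum_I(-1)^{k-|I|}\,\Theta(x_I;a_I,b_I)=\pm\lambda^k\big(\gamma^{\rm top}(y_{\mathfrak P_k^1})-\gamma^{\rm top}(y_{\mathfrak P_k^0})\big).$$

*Proof.* **Step 1: local lifts.** Let $v\in S_0$. Then $\boldsymbol\chi|_{G_v}$ is the same at all vertices. Choose admissible lifts of the $a_I|_{G_v}$. By Lemma 4.1 and saturation, they form a $\Lambda$-linear combination $\mathbf a_v$ of admissible cocycles, with $\mathbf a_v\equiv\mathbf a\bmod\mathfrak m^k$. The same applies to $\mathbf b$.

Now let $v=\mathfrak P_i^0$ or $\mathfrak P_i^1$, with elements $\tau,y$, and put $s=s(\tau)$. Modulo $\mathfrak m^k$, the cochain $\mathbf a-dm_i$ is a cocycle of $G_v$ that vanishes on inertia. Write its value at $y$ as $u_0+(\lambda-s)u_1$, where $u_0,u_1$ do not involve $t_i$. By (4.1), applied at the vertices where $s=\lambda$, we have $u_0\equiv0\bmod\mathfrak m^{k-1}$.

Since $s(\lambda-s)=0$, inertia fixes $(\lambda-s)T\otimes\Lambda$. So there is a cocycle $\mathbf c_v$ with values in this submodule that vanishes on inertia and has $\mathbf c_v(y)=(\lambda-s)u_1$. Put $\mathbf a_v=dm_i+\mathbf c_v$. Then $\mathbf a_v\equiv\mathbf a\bmod\mathfrak m^{k-1}$. It is admissible at every vertex: it is a coboundary where $s=\lambda$, and it is unramified where $s=0$.

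Apply (2.1) over $\Lambda/\mathfrak m^{k+1}$ with $\mathfrak j=\mathfrak m^{k-1}$. The result $\boldsymbol\Theta$ has value $\Theta(x_I;a_I,b_I)$ at $I$. So the sum in the proposition is $\lambda^k$ times the coefficient of $t_1\cdots t_k$ in $\boldsymbol\Theta$. We need this coefficient only modulo $\lambda$, and $\mathfrak m^{k+1}\subset\lambda\Lambda$. From now on we work over $\Lambda'[t]/(t^2)$, and write $\mathbf a_v=\alpha_v+t\alpha'_v$.

**Step 2: existence of $\gamma$.** The class of $\beta\cup\alpha$ is trivial at $v\in S_0$ by admissibility. At the other places of $S'$, (4.6) shows that $\alpha$ and $\beta$ vanish on inertia after subtracting coboundaries, so (U) applies. Since $S'$ generates the class group, $H^2(G_{S'},\mu_\ell)$ injects into the sum of the local groups. Hence $\gamma$ exists.

**Step 3: a choice of $\epsilon$.** Let $\psi\beta$ denote the pointwise product. Direct expansion gives
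$$d\mathbf a=t(\psi\cup\alpha+d\alpha'),\qquad d(\psi\beta)=-\psi\cup\beta-\beta\cup\psi .$$
It follows that
$$\epsilon=-t\big(\psi\cup\gamma+(\psi\beta)\cup\alpha+\beta\cup\alpha'\big)\tag{4.7}$$
satisfies $d\epsilon=t(\beta\cup\psi\cup\alpha+\beta\cup d\alpha')=\mathbf b\cup d\mathbf a$.

**Step 4: the places of $S'$.** Here $\psi|_{G_v}=0$ by (4.5). So the coefficient of $t$ in $\epsilon+\mathbf b\cup(\mathbf a-\mathbf a_v)$ is
$$-\beta\cup\alpha_v'+\beta'\cup(\alpha-\alpha_v).$$
For $v\in S_0$ the second term is zero, and the first has invariant zero by admissibility.

Let $v=\mathfrak P_i^0$ or $\mathfrak P_i^1$ with $i<k$. The cocycle $\alpha_v'$ vanishes on inertia, and so does $\beta$ up to a coboundary. So the first term has invariant zero by (U). The cocycle $\alpha-\alpha_v$ vanishes on inertia and is killed by $\mathfrak m'$. By (4.6), $\beta'\bmod\mathfrak m'$ is a cocycle of $G_v$ that vanishes on inertia. So (U) also disposes of the second term.

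**Step 5: the places $\mathfrak P_k^0$ and $\mathfrak P_k^1$.** Since $m_k=0$, Step 1 shows that $\mathbf a|_{G_v}$ vanishes modulo $(t)+\mathfrak m^{k-1}$. The same holds for $\mathbf b$. Thus $\alpha$ and $\beta$ are multiples of $t_1\cdots t_{k-1}$ on $G_v$. Hence $(\psi\beta)\cup\alpha$ and $\beta\cup\alpha$ vanish on $G_v$, and $\gamma|_{G_v}$ is an unramified homomorphism.

The terms $t\beta\cup\alpha'$ and $\mathbf b\cup(\mathbf a-\mathbf a_v)$ depend only on $\mathbf a,\mathbf b,\mathbf a_v$ modulo $\mathfrak m^k$, and on the Galois action modulo $\mathfrak m$. All of these factor through the unramified quotient of $G_v$. By (U), these terms contribute nothing.

Only $-t\,\psi\cup\gamma$ remains. The formula for the tame symbol gives $\operatorname{inv}_v(\psi\cup\gamma)=\pm\psi(\tau)\gamma(y)$. Adding the two places proves the proposition. ∎

We also need the one-dimensional version.

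**Lemma 4.3.** *Let $\mathfrak P^0,\mathfrak P^1$ be points of a one-dimensional grid, over distinct primes of $K$, whose characters agree on $G_v$ for all $v\in S_0$. Let $a,b$ lie in $Z_1,Z_1^*$ for both points, and vanish on $G_{\mathfrak P^0}$ and $G_{\mathfrak P^1}$. Then $b\cup a=-d\gamma$ for some $\gamma:G_{S_0}\to\mathbb F_\ell(1)$. For any such $\gamma$, the two values of $\Theta_1(a,b)$ differ by $\pm\lambda\big(\gamma(y_{\mathfrak P^1})-\gamma(y_{\mathfrak P^0})\big)$.*

*Proof.* Repeat the argument with $k=1$, over $\Lambda/\mathfrak m^2$ and with $\mathfrak j=\mathfrak m$. Use the same lifts at both vertices, and take $\mathbf a_v=0$ at the two primes. Modulo $\lambda$ we have $\alpha'=0$, and $\mathbf a=\mathbf a_v$ on each $G_v$. So the local terms are the restrictions of (4.7). These are zero on $S_0$, and equal $-t\,\psi\cup\gamma$ at the two primes. ∎

### 4.4. A commutator

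The equation $d\gamma=-\beta\cup\alpha$ says that
$$\varrho(\sigma)=\begin{pmatrix}\sigma&\langle\beta(\sigma),\sigma(\cdot)\rangle&\gamma(\sigma)\\0&\sigma&\alpha(\sigma)\\0&0&1\end{pmatrix}\tag{4.8}$$
is a representation of $G_{S'}$ on $\Lambda'(1)\oplus(T\otimes\Lambda'(\chi'))\oplus\Lambda'$. The order of its image is bounded in terms of $k$, $r$ and $\ell$.

**Lemma 4.4.** *In the setting of Proposition 4.2, let $\tau_i$ be a conjugate of $\tau_{\mathfrak P_i^1}$ for each $i<k$. Put*
$$g=[\tau_{k-1},[\dots,[\tau_2,\tau_1]\dots]]\in G_F.$$
*Then $\alpha(g)$ and $\beta(g)$ are multiples of $t_1\cdots t_{k-1}$, and $\gamma^{\rm top}(g)$ is the left side of (4.4).*

*Proof.* Let $\mathsf H$ be the projection to the middle summand. Let $\mathsf A_m$, $\mathsf B_n$ and $\mathsf C_z$ be the matrices whose only nonzero entry is $m$, $\langle n,\cdot\rangle$ or $z$, in position $(2,3)$, $(1,2)$ or $(1,3)$ respectively. The $\mathsf C_z$ commute with all of these, and
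$$[\mathsf H,\mathsf A_m]=\mathsf A_m,\qquad[\mathsf H,\mathsf B_n]=-\mathsf B_n,\qquad[\mathsf B_n,\mathsf A_m]=\mathsf C_{\langle n,m\rangle}.$$

By (4.6) and the cocycle rule,
$$\varrho(\tau_i)=(1+\mathsf C_{\gamma(\tau_i)})(1+t_i\mathsf X_i),\qquad\mathsf X_i\equiv\mathsf H+\mathsf A_{m(\tau_i)}+\mathsf B_{n(\tau_i)}\pmod{\mathfrak m'}.$$
Since $t_i^2=0$,
$$\varrho(g)=1+t_1\cdots t_{k-1}\,[\mathsf X_{k-1},[\dots,[\mathsf X_2,\mathsf X_1]\dots]].$$

Put $m=m(\tau_1)-m(\tau_2)$ and $n=n(\tau_1)-n(\tau_2)$. By induction on $j\ge2$, the iterated bracket of $\mathsf X_1,\dots,\mathsf X_j$ is $\mathsf A_m+(-1)^{j-1}\mathsf B_n$ plus some $\mathsf C_z$, modulo $\mathfrak m'$. Take $j=k-2$ and bracket with $\mathsf X_{k-1}$. The corner entry is $\langle n(\tau_{k-1}),m\rangle+(-1)^k\langle n,m(\tau_{k-1})\rangle$. ∎

## 5. Cancellation

**Proposition 5.1.** *For every lattice $T$ and every good grid of dimension $k\ge4$,*
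$$\mathbb P\big(W(x)\times W^*(x)\text{ contains a nondegenerate pair}\big)\le2\,\mathbb P\big(Q_{k-1}(\chi_x)\ne Q_{k+1}(\chi_x)\big)+o(1).$$

*Proof.* Let $\mathcal D(x)$ be the module of pairs of labels of elements of $W(x)\times W^*(x)$. It is a submodule of a fixed module of length $O((\log\log X)^2)$.

Fix a type, a submodule $\mathcal D$, and a nondegenerate pair of labels in $\mathcal D$. Number the coordinates as in (4.4). Let $\mathcal Z$ be the set of points of this type with $\mathcal D(x)\supset\mathcal D$. For $x\in\mathcal Z$, let $(a_x,b_x)$ be the pair with the chosen labels. Fix a character $e$ of $\mathcal O/\lambda^{k+1}$ that is nontrivial on $\lambda^k\mathcal O$, and put
$$h(x)=1_{\mathcal Z}(x)\,e\big(\Theta(x;a_x,b_x)\big).$$

*Claim: $\mathbb E\,h$ is negligible.*

We use the box inequality (see [Go]), which is $k$ applications of Cauchy–Schwarz. If $|h_i|\le1$ and $h_i$ does not depend on the $i$-th coordinate, then
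$$\Big|\mathbb E\,h\prod_ih_i\Big|^{2^k}\le\mathbb E_{x^0,x^1}\prod_{I\subset[k]}\mathcal C^{|I|}h(x_I),\tag{5.1}$$
where $\mathcal C$ is complex conjugation. Apply this first with all $h_i=1$. Pairs $(x^0,x^1)$ that are not cubes have negligible probability.

Fix $x^0$ and write $x^1=(z,\mathfrak P)$ with $z\in P_1\times\dots\times P_{k-1}$. The lower face depends only on $z$. If it is the lower face of some cube contained in $\mathcal Z$, choose $\gamma_z$ as in Proposition 4.2, let $\varrho_z$ be the representation (4.8), and put
$$f_z(y)=1_{\bar b(y)=0}\cdot e\big(\pm\lambda^k\gamma_z^{\rm top}(y)\big)\qquad(y\in G_F).$$
Otherwise put $f_z=0$. Here $\bar b$ is the common reduction of the $b_x$. Note that $\bar b(y_{\mathfrak P_k})=0$ for every point of $\mathcal Z$, by (4.1) for $b$.

By Lemma 4.1, if all vertices other than $x_{[k]}$ lie in $\mathcal Z$, then so does $x_{[k]}$. With the appropriate fixed sign in $f_z$, Proposition 4.2 therefore gives, for every cube,
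$$\prod_I\mathcal C^{|I|}h(x_I)=f_z(y_{\mathfrak P})\,\overline{f_z(y_{\mathfrak P_k^0})}\prod_{k\in I\ne[k]}1_{\mathcal Z}(x_I).$$

Each indicator on the right is independent of some coordinate of $z$. Apply (5.1) in the $k-1$ coordinates of $z$, and then Jensen's inequality in $x^0$ and $\mathfrak P$. It remains to show that
$$\mathbb E_{x^0,z^0,z^1}\big|\mathbb E_{\mathfrak P}\,f(y_{\mathfrak P})\big|,\qquad\text{where }f=\prod_{J\subset[k-1]}\mathcal C^{|J|}f_{z_J},\tag{5.2}$$
is negligible. We may assume that the coordinates of $x^0,z^0,z^1$ lie over distinct primes, and that all the $\varrho_{z_J}$ are defined.

Use nondegeneracy to form the commutator $g$ of Lemma 4.4 from inertia elements at the coordinates of $z^0$, with $\gamma^{\rm top}_{z^0}(g)\ne0$. If $J\ne\emptyset$, then $\varrho_{z_J}$ is unramified at one of these primes. So $\varrho_{z_J}(g)=1$ and $f_{z_J}(yg)=f_{z_J}(y)$.

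For $J=\emptyset$ we have $\bar b(yg)=\bar b(y)$ and
$$\gamma(yg)=\gamma(y)+\gamma(g)+\langle\beta(y),y\alpha(g)\rangle.$$
The last term vanishes when $\bar b(y)=0$, because $\mathfrak m'$ kills $\alpha(g)$.

Thus right translation by $g$ multiplies $f$ by a nontrivial root of unity, and $f$ has mean zero on $G_F$. It factors through a Galois extension of $K$ whose degree is bounded in terms of $R$, hence is at most $D$. That extension is unramified outside $S_0$ and the primes below $x^0,z^0,z^1$. By Lemma 3.2(2), (5.2) is negligible. This proves the claim.

Now partition the grid into *atoms* on which the type and $\mathcal D(x)$ are constant. Consider an atom whose module $\mathcal D$ contains a nondegenerate pair of labels, and fix one such pair. By Möbius inversion in the poset of submodules,
$$1_{\mathcal D(x)=\mathcal D}=\sum_{\mathcal D'\supset\mathcal D}\mu(\mathcal D,\mathcal D')\,1_{\mathcal D(x)\supset\mathcal D'}.$$
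The numbers of types, of submodules and of chains of submodules are all at most $\exp((\log\log X)^{O(1)})$. The number of chains bounds $|\mu|$. By the claim, $\mathbb E\big[1_{\rm atom}\,e(\Theta(x;a_x,b_x))\big]$ is negligible, and so is the sum of the absolute values over all such atoms.

On each such atom, therefore, the set where $\Theta=0$ has measure at most that of the set where $\Theta\ne0$, up to a negligible total error. Now apply (4.2). ∎

## 6. A uniform bound

**Proposition 6.1.** *There are constants $N_0$ and $C_0$, independent of $R$, such that for large $X$, every $T\in\mathcal T$ and every good one-dimensional grid,*
$$\mathbb E\,\operatorname{length}Q_{N_0}(\chi_x)\le C_0 .$$

*Proof.* The $O(1)$ terms in this proof are independent of $R$ once $X$ is large. A cocycle $b$ in $\bar T^*$ restricts to a homomorphism on $G_F$. Call $b$ *full* if $b(G_F)=\bar T^*$. Let $\kappa_T(\mathfrak P)$ be the number of full $b\in Z_1^*$ that vanish on $G_{\mathfrak P}$ and lift to $Z_2^*$.

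**Step 1: $\mathbb E\,\kappa_T=O(1)$ for every lattice $T$.** Let $\mathcal A$ be the Galois group over $F$ of the maximal abelian extension of exponent dividing $q$ that is unramified outside $S_0$. It has order $\exp(O(|S_0|))$. Partition the grid into *classes* according to the image of $y_{\mathfrak P}$ in $\mathcal A$.

Let $U\subset Z_1$ and $U^*\subset Z_1^*$ consist of the cocycles that vanish on $G_{\mathfrak P}$. These are the cocycles of $G_{S_0}$ that satisfy the conditions at $S_0$ and vanish at $y_{\mathfrak P}$. By (3.3), the local characters at $S_0$ depend only on the class. Hence so do $U$ and $U^*$. They have codimension at most $2r$, so $|U^*|\ll|U|$ by Lemma 2.1.

Let $e$ be a character of $\mathcal O/\lambda^2$ that is nontrivial on $\lambda\mathcal O$. By Lemma 2.2 and orthogonality,
$$\kappa_T(\mathfrak P)\le\frac1{|U|}\sum_{b\in U^*\text{ full}}\ \sum_{a\in U}e(\Theta_1(a,b)).\tag{6.1}$$

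Fix a class and a full $b$. Suppose first that $\langle b(\sigma),a(\sigma')\rangle=\langle b(\sigma'),a(\sigma)\rangle$ for all $\sigma,\sigma'\in G_F$. Choose $\sigma_1,\dots,\sigma_r\in G_F$ such that the $b(\sigma_i)$ form a basis. Then $a$ is determined by its values at the $\sigma_i$ and at coset representatives of $G_F$ in $G_K$. There are $O(1)$ such $a$ for each $b$, so these terms contribute $O(1)$ to (6.1).

For any other $a$, take $\gamma$ as in Lemma 4.3. By (4.8) there is a commutator $g$ of two elements of $G_F$ with $a(g)=b(g)=0$ and $\gamma(g)\ne0$. For each character $\theta$ of $\mathcal A$, translation by $g$ shows that $\theta(y)\,e(\pm\lambda\gamma(y))$ has mean zero on $G_F$. This function factors through a Galois extension of $K$ of bounded degree, unramified outside $S_0$.

The indicator of the class is an average of unimodular multiples of the characters $\theta$. Apply Lemma 4.3 with a fixed base point in the class, and use the regularity of $S_0$. This shows that $\mathbb E[1_{\rm class}\,e(\Theta_1(a,b))]$ is negligible. There are only $\exp(O(|S_0|))$ such terms. This proves Step 1.

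**Step 2: changing the lattice.** Choose $c$ such that every sublattice of $T^*$ not contained in $\lambda T^*$ contains $\lambda^cT^*$. Put $N=c+2$. Let $B\subset Z_N^*$ consist of the cocycles that vanish on $G_{\mathfrak P}$ and on a fixed set of coset representatives of $G_F$ in $G_K$. Its index is $O(1)$.

Let $b\in B$ be nonzero modulo $\lambda$. The preimage in $T^*$ of the span of its values is a lattice, which we write as $T_1^*$. We have $\lambda^cT^*\subset T_1^*\subset T^*$, so $\lambda^NT^*\subset\lambda^2T_1^*$. The admissible local lifts of $b$ take values in $T_1^*$. Thus $b$ defines an element of $Z_2^*$ for the lattice $T_1$.

Its reduction modulo $\lambda T_1^*$ is full, because $b(G_F)=b(G_K)$. This reduction determines $b\bmod\lambda T^*$. Hence
$$|B\bmod\lambda|\le1+\sum_{T_1}\kappa_{T_1}(\mathfrak P),$$
where the sum is over a fixed finite set of lattices. By Step 1, the image of $Z_N^*$ in $Z_1^*$ has average size $O(1)$.

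Finally, by saturation, an element of $Z_{N+1}^*$ that vanishes modulo $\lambda$ is $\lambda$ times an element of $Z_N^*$. So $|Q_{N+1}|\le|\operatorname{im}(Z_N^*\to Z_1^*)|^2$. Take $N_0$ to be the largest value of $N+1$ for $T\in\mathcal T$. ∎

## 7. Proof of Theorem 1.4

Call $\varphi$ *exceptional* if both Selmer groups are nonzero. Put $M=2\cdot4^{\ell^{2r}}+1$.

For $3\le j\le R/M$, fix $M$ disjoint *blocks* of size $j$ in $\{1,\dots,R\}$. Let $\mathcal I_j$ be the collection of sets made of two whole blocks and the first two or three elements of a third block. Then $|\mathcal I_j|\le2M^3$, and each member has size $2j+2$ or $2j+3$.

**Lemma 7.1.** *Let $x$ be a point of an $R$-dimensional grid with $\varphi_x$ exceptional. For each $j$ there are $I\in\mathcal I_j$ and $T\in\mathcal T$ with the following property. In the grid obtained by freezing the coordinates outside $I$, the point $x$ carries a nondegenerate pair for $T$.*

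*Proof.* Choose cocycles $a$ in $V_\chi$ and $b$ in $V_\chi^*$ that represent nonzero Selmer classes. For a conjugate $\tau$ of $\tau_{\mathfrak P_i}$, call $m(\tau)=a(\tau)/\lambda\in V$ a *colour of $i$*. All these $\tau$ act as the same scalar $\zeta$. So adding a coboundary to $a$ translates all colours by one vector.

Let $a_i$ be the cocycle cohomologous to $a$ with $a_i(\tau_{\mathfrak P_i})=0$, and let $T_i$ be the $\mathcal O$-span of its values. It is nonzero, bounded and Galois stable. Since $V$ is irreducible, $T_i$ is a lattice. We have
$$m(\tau)-m(\tau_{\mathfrak P_i})=a_i(\tau)/\lambda,\qquad a_i(\sigma\tau_{\mathfrak P_i}\sigma^{-1})=-\lambda\,a_i(\sigma).$$
So the differences of the colours of $i$ span $T_i$, while all colours of all indices lie in $m(\tau_{\mathfrak P_i})+\lambda^{-1}T_i$. In particular $\lambda T_1\subset T_i$ for every $i$.

The *span* of a block is the smallest coset of an $\mathcal O$-submodule that contains the colours of its indices. It is a coset of a Galois stable lattice, because $m(\sigma\tau\sigma^{-1})=\sigma m(\tau)-a(\sigma)$. It is also a union of cosets of $\lambda T_1$ inside $m(\tau_{\mathfrak P_1})+\lambda^{-1}T_1$. So there are at most $2^{\ell^{2r}}$ possible spans. The same holds for $b$ and its colours $n(\tau)=b(\tau)/\lambda$.

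By the choice of $M$, three blocks $B_1,B_2,B_3$ have the same span for $a$ and the same span for $b$. Let $i'$ and $i''$ be the first two elements of $B_3$. Replace $a,b$ by $a_{i'},b_{i'}$. The common spans are now lattices $T\subset V$ and $T'\subset V^*$, and they contain all the values of $a$ and $b$. Rescale $a$ so that $T\in\mathcal T$. Rescale $b$ so that $T'\subset T^*$ but $T'\not\subset\lambda T^*$.

Put $\tau''=\tau_{\mathfrak P_{i''}}$. The vectors $m(\tau)-m(\tau'')$ with $\tau$ from $B_1$ span $T$. The vectors $n(\tilde\tau)$ with $\tilde\tau$ from $B_2$ span $T'$. So we can choose $\tau$ and $\tilde\tau$ with
$$\big\langle n(\tilde\tau),\,m(\tau)-m(\tau'')\big\rangle\not\equiv0\pmod\lambda .$$
Since $\ell$ is odd, (4.4) holds with $(\tau_1,\tau_2,\tau_{k-1})=(\tau,\tau'',\tilde\tau)$ for at least one parity of $k$.

Let $I$ consist of $B_1$, $B_2$ and the first two or three elements of $B_3$, so that $k=|I|$ has that parity. Take $i'$ as the last coordinate. Then $(a,b)\bmod\lambda^k$ lies in $W(x)\times W^*(x)$ and is nondegenerate. ∎

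*Proof of Theorem 1.4.* Put $j_0=\max(N_0,3)$. Let $\nu\ge1$ be arbitrary, and take $R=M(j_0+\nu)$. Let $\mathbb P$ be the uniform measure on the set $\mathcal G$ of Lemma 3.1.

For any fixed set of frozen coordinates, the subgrids that are not good consist of atypical points. So they have total measure $o(1)$. For $j_0\le j<j_0+\nu$, Lemma 7.1 and Proposition 5.1 give
$$\mathbb P(\text{exceptional})\le4M^3\sum_{T\in\mathcal T}\mathbb P\big(Q_{2j+1}\ne Q_{2j+4}\text{ for }T\big)+o(1).$$

For given $\chi$ and $T$, the sequence $Q_N$ decreases. So the number of $j\ge j_0$ with $Q_{2j+1}\ne Q_{2j+4}$ is at most $2\operatorname{length}Q_{N_0}$. Sum over $j$, and apply Proposition 6.1 after freezing all coordinates but one. This gives
$$\nu\cdot\mathbb P(\text{exceptional})\le8M^3|\mathcal T|\,C_0+o(1).$$

We have $|\mathcal G|\le|\mathcal F(3X)|\ll|\mathcal F(X)|$, with a constant independent of $R$. By Lemma 3.1, the exceptional $\varphi$ therefore have upper density $O(1/\nu)$. Since $\nu$ is arbitrary, they have density zero. ∎

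## 8. Proofs of the applications

*Proof of Theorem 1.1.* Let $\varphi$ be surjective, with field $L$. The corank of $\mathrm{Sel}_{\ell^\infty}(A/L)$ is the dimension of the Bloch–Kato group $H^1_f(L,V_\ell A)$ [BK, §3]. Decompose this group under $\Gamma$. It suffices to show that, for each $\eta\ne1$, we have $H^1_f(K,V_\ell A\otimes\chi)=0$ for almost all $\varphi$.

By Faltings' theorems, $V_\ell A\otimes\Phi$ is a direct sum of irreducible representations $V$, each the image of an idempotent $u\in\mathrm{End}_K(A)\otimes\Phi$. The Bloch–Kato conditions for $V_\chi$ and $V_\chi^*$ are exact annihilators [BK, Proposition 3.8]. By Theorem 1.4, it is enough to show that the two Selmer groups have the same dimension.

Neither representation has nonzero Galois invariants, by weights. The Greenberg–Wiles formula and [BK, Corollary 3.8.4] give
$$\dim H^1_f(K,V_\chi)-\dim H^1_f(K,V^*_\chi)=\sum_{v\mid\ell}\dim_\Phi D_{{\rm dR},v}(V_\chi)/\mathrm{Fil}^0-\sum_{v\mid\infty}\dim_\Phi V_\chi^{G_v}.$$
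As $\chi$ has finite odd order, the right side does not depend on $\chi$. It equals
$$\dim u(\mathrm{Lie}\,A\otimes_{\mathbb Q}\Phi)-\dim u(H\otimes_{\mathbb Q}\Phi),\qquad H=\bigoplus_{v\mid\infty}H_1(A(\bar K_v),\mathbb Q)^{G_v}.$$
Complex uniformization gives $H\otimes\mathbb R\cong\mathrm{Lie}\,A\otimes_{\mathbb Q}\mathbb R$ as $\mathrm{End}_K(A)$-modules. So $H$ and $\mathrm{Lie}\,A$ have the same character, and the difference is zero. This proves the statement about coranks.

For these $L$, the nontrivial isotypic parts of $A(L)\otimes\overline{\mathbb Q}_\ell$ vanish. Hence $A(L)/A(K)$ is finite. We finish as in [MR1]. Apply Lemma 3.1 to every $\eta\ne1$, with $R>[K:\mathbb Q]$. For any fixed finite set of primes, almost all $L$ have the following property.

$(*)$ Every subextension $L'\ne K$ of $L/K$ is ramified at two primes outside that set, of different residue characteristics.

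If $A(L)\ne A(K)$, there are a point $P\in A(L)\setminus A(K)$ and a prime $p$ with $pP\in A(K)$. Then $K(P)/K$ is unramified outside $p$ and the primes of bad reduction. This contradicts $(*)$. ∎

*Proof of Corollary 1.2.* By $(*)$, finitely many points do not matter, so we may assume that $C$ is smooth and projective. Let $J$ be its Jacobian. Choose a $K$-rational divisor $D_0$ of degree $\delta>0$. The curve embeds in $\mathrm{Pic}^1_C$, and $z\mapsto\delta z-D_0$ is a finite étale map $\mathrm{Pic}^1_C\to J$.

If $J(L)=J(K)$, each $P\in C(L)$ maps to a $K$-point of $J$. By the Chevalley–Weil theorem, $K(P)/K$ is unramified outside a fixed finite set. By $(*)$, $K(P)=K$. ∎

*Proof of Corollary 1.3.* Let $f$ be the newform of $E$. Write $\chi=\chi_1\chi_2$, where the conductor of $\chi_1$ is prime to $\ell$ and $\chi_2$ factors through the cyclotomic $\mathbb Z_\ell$-extension. The newform $f\otimes\chi_1$ is ordinary and has the same residual representation as $f$.

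Emerton, Pollack and Weston [EPW, Corollary 1] proved that the main conjecture with $\mu=0$ passes between ordinary newforms with the same absolutely irreducible, $\ell$-distinguished residual representation. So it holds for $f\otimes\chi_1$.

If $L(E,\chi,1)=0$, the $\ell$-adic $L$-function of $f\otimes\chi_1$ vanishes at the point corresponding to $\chi_2$. The main conjecture and Mazur's control theorem then give $H^1_f(\mathbb Q,V_\ell E\otimes\chi)\ne0$. By Theorem 1.1, such $\chi$ have density zero.

Now suppose that $L(E,1)\ne0$, and that $\ell$ is large with $a_\ell\ne0,1$. The value of the $\ell$-adic $L$-function of $E$ at the trivial character is $(1-\alpha_\ell^{-1})^2L(E,1)/\Omega_E$, where $\alpha_\ell$ is the unit root. This is an $\ell$-adic unit. The characteristic power series of the Selmer group is also a unit, by Kolyvagin's finiteness theorem and [Gr, Theorem 4.1]. So the main conjecture holds with $\mu=0$. Finally, $E[\ell]$ is irreducible for large $\ell$. ∎
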